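\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{them}[prop]{Theorem}
\newtheorem{scholium}[prop]{Scholium}
\newtheorem{mainthem}{Theorem}
\renewcommand{\themainthem}{\Alph{mainthem}}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{numex}[prop]{Example}

\renewcommand{\O}{\mathcal O}
\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\aaa}{\mathbb A}
\newcommand{\Mm}{\mathfrak m}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\QC}{QCoh}
\DeclareMathOperator{\pd}{pd}

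\title{{\bf\LARGE Hidden Smoothness:}\\
{\bf\Large Perfect Derived Structures on Schemes and Stacks}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
We prove that every scheme of finite type over a noetherian ring is the
truncation of a derived scheme with perfect cotangent complex. No
embedding into a smooth scheme is assumed, and the characteristic is
arbitrary. The result extends to algebraic spaces and to large classes of
stacks. We deduce that every quasi-compact and quasi-separated derived
algebraic space is an inverse limit of derived algebraic spaces which are
homotopically of finite presentation over $\zz$.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

The hidden smoothness principle (see \cite{Kon}) predicts that a singular
moduli space is the truncation of a derived space which is smooth in a
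derived sense. Behrend \cite{Beh} isolated the finiteness condition which
expresses this smoothness. His affine building blocks are the {\em perfect
resolving algebras}: quasi-free differential graded algebras in
non-positive degrees, with finitely many generators in each degree and
with perfect cotangent complex. He proved that locally finitely many
generators suffice \cite[Theorem~3.8]{Beh}.

Following him, we call a derived scheme {\em perfect} if its truncation is
of finite presentation and its cotangent complex is perfect. The same
condition also goes by the name {\em homotopically of finite
presentation}. Two global questions decide how far a theory of such
objects reaches:

(i) Which ordinary schemes are truncations of perfect derived schemes?

(ii) Which derived schemes are limits of perfect ones?

For affine schemes both questions are easy, because one can choose
equations. A quasi-projective scheme is the zero locus of a section of a
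vector bundle on a smooth scheme, which settles~(i) for it. Many moduli
spaces get a perfect derived structure from their moduli problem. On a
general scheme none of this is available, and different local choices of
equations give derived structures which do not agree on overlaps.

We show that the answer to both questions is: all of them, subject to the
obvious finiteness conditions.

\subsubsection*{The main results}

Throughout, schemes, algebraic spaces and algebraic stacks are derived,
unless we call them {\em ordinary}. They are always quasi-compact and
quasi-separated.

\begin{mainthem}\label{A}
Let $k$ be an ordinary noetherian ring and $X$ an algebraic stack almost
of finite presentation over $k$, for example an ordinary stack of finite
type. Assume one of the following:

(i) $X$ is a scheme, an algebraic space, or a Deligne--Mumford stack with
separated diagonal,

(ii) $k\supset\qq$, and $X$ has a separated representable \'etale cover by
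a stack $[T/\GL_r]$, with $T$ quasi-affine.

\noindent Then for every $n\geq1$ there is a closed immersion $X\to X'$
into a perfect stack over $k$, such that $\pi_i\O_{X'}\to\pi_i\O_X$ is an
isomorphism for all $i<n$. In particular, $X$ and $X'$ have the same
truncation.
\end{mainthem}

By \cite[Theorem~1.1]{AHR}, Case~(ii) contains every ordinary stack of
finite type over $\mathbb C$ with affine diagonal and reductive
stabilizers at closed points. We do not treat Artin stacks outside (i)
and~(ii).

\begin{mainthem}\label{B}
Let $X\to S$ be a morphism of algebraic spaces, or a morphism from a
Deligne--Mumford stack with separated diagonal to an affine scheme. Then
$$X=\varprojlim X_\alpha\,,$$
for a cofiltered system of perfect morphisms $X_\alpha\to S$ with affine
transition maps. If the truncation of $X\to S$ is of finite presentation,
then $X\to S$ factors as $X\to X'\to S$, where $X'\to S$ is perfect and
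$X\to X'$ is an isomorphism on truncations.
\end{mainthem}

For $S=\spec\zz$, this is absolute noetherian approximation with the
strongest finiteness condition of derived geometry. The structure sheaf of
$X$ need not be bounded.

One cannot improve `perfect' to `quasi-smooth' in Theorem~\ref{A}. In
Example~\ref{ex.amp} we give an integral, non-separated scheme of
dimension $d$, on which every perfect derived structure has amplitude at
least $d-1$.

The classical counterpart of Theorem~\ref{B} is due to Thomason--Trobaugh
\cite[Appendix~C]{TT}, Conrad--Lieblich--Olsson \cite{CLO} and Rydh
\cite{Ry2}, and we use it. Lurie \cite[\S4.4]{SAG} develops approximation
for truncated objects. To\"en \cite{To} descends derived schemes which are
already perfect along a limit of base rings. Global differential graded
resolutions of quasi-projective schemes go back to Ciocan-Fontanine and
Kapranov \cite{CFK}.

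The linear counterpart of Theorem~\ref{A} is the approximation of coherent
complexes by perfect ones, due to Lipman--Neeman \cite{LN}; see
\cite{HR,HLLP} for stacks. Applied to the cotangent complex, it gives an
obstruction theory, but not a sheaf of rings. The passage from obstruction
theories to spectral structures, and hence to derived structures over
$\qq$, was studied by Sch\"urg \cite{Sch}. The journal version asserts
that this passage is always possible, while the arXiv version is stated
subject to further conditions. We use neither, and we do not prescribe the
cotangent complex in advance.

Our method is a non-linear version of Thomason's extension trick. A
perfect complex $E$ on an open subscheme need not extend, but $E\oplus
E[1]$ does \cite{TT}. Likewise, a perfect derived structure $U'$ on an
open subscheme need not extend. We show that, on a chart, the {\em loop
space}
$$\Map(S^N,U')\,,\qquad\text{$N$ odd}\,,$$
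does. The reason is that an odd sphere is a join of circles, and that a
circle turns a retract of a finite object into a finite object. The latter
fact is Mather's mapping torus trick \cite{Ma}, from the theory of Wall's
finiteness obstruction. (See \cite{Ef} for that obstruction in the setting
of differential graded categories.) The loop space is intrinsic, so it
exists on all of $U'$ and not only on the chart. For large $N$ it differs
from $U'$ only in high degrees. These two properties allow us to glue.

\subsubsection*{Overview}

Section~\ref{sec.thick} fixes terminology and collects what we need about
thickenings and loop spaces. Section~\ref{sec.ext} contains the extension
theorem (Theorem~\ref{ext}), which is the heart of the paper. In
Section~\ref{sec.exist} we prove Theorem~\ref{A} and give two examples.
Section~\ref{sec.approx} derives Theorem~\ref{B} from Theorem~\ref{A}.

\section{Perfect stacks and thickenings}\label{sec.thick}

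\subsection{Review and terminology}

Our references for derived geometry are \cite{TV,DAG,SAG}. Rings are
simplicial commutative rings. Over $\qq$, one may use differential graded
algebras in non-positive degrees instead. Categories are
$\infty$-categories, and all limits, colimits and tensor products are
derived. We write $\Hom=\pi_0\Map$ and $\pi_i=h^{-i}$. A complex is {\em
$n$-connective} if $\pi_i=0$ for $i<n$, {\em connective} if it is
$0$-connective, and {\em discrete} if $\pi_i=0$ for $i\neq0$.

\paragraph{Stacks}

A stack is a sheaf of spaces on affine schemes, for the \'etale topology.
It is {\em algebraic} if it is geometric in the sense of \cite{TV} and its
truncation $X_\cl$ is a quasi-compact and quasi-separated ordinary
algebraic stack. The words {\em quasi-affine}, {\em separated}, {\em
representable}, {\em immersion} and {\em closed immersion} refer to
truncations. A morphism is affine if and only if its truncation is.
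\'Etale morphisms and open immersions are meant in the derived sense.
Representable \'etale stacks over $X$ are equivalent, by truncation, to
those over $X_\cl$.

\begin{defn}
A morphism $X\to S$ of algebraic stacks is {\bf perfect} if its truncation
is of finite presentation and $L_{X/S}$ is a perfect complex.
\end{defn}

This is the terminology of \cite{Beh}. It does not imply finite
Tor-dimension.

Until Section~\ref{sec.approx}, everything is over a fixed ordinary
noetherian ring $k$, and $L_X=L_{X/k}$. A stack $X$ is {\em almost of
finite presentation} if $X_\cl$ is of finite type and all $\pi_i\O_X$ are
coherent. Perfect stacks have this property. They are closed under fibered
products, and every morphism between them is perfect.

\paragraph{Projective dimension}

The next notion lets us treat finite stabilizers in all characteristics.

\begin{defn}
A perfect complex $E$ on $X$ has {\bf projective dimension} $\pd E\leq b$
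if $\Hom(E,H[i])=0$ for all $i>b$ and all discrete $H\in\QC(X)$. A perfect
stack $X$ is {\bf strongly perfect} if $\pd L_X<\infty$.
\end{defn}

If $X_\cl$ has finite cohomological dimension, for example if it is an
algebraic space, then every perfect complex has finite projective
dimension. A reader interested only in schemes may therefore ignore the
word `strongly'.

\begin{lem}\label{pd}
(i) The number $\pd E$ depends only on $E|X_\cl$. If $\pd E\leq b$, then
$\Hom(E,F)=0$ for every $(b+1)$-connective $F$.

(ii) If $f$ is quasi-affine and $f_*$ has cohomological dimension $\leq
c$, then $\pd f^*E\leq\pd E+c$.

(iii) Finiteness of $\pd$ is preserved by shifts, cones, quasi-affine
pullback, and tensor product with any perfect complex.
\end{lem}
\begin{proof}
Discrete complexes come from $X_\cl$, and $F$ is the limit of its
Postnikov tower. This gives~(i). The rest follows from~(i) by adjunction.
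\end{proof}

\paragraph{Algebras}

Let $\Alg(X)$ be the category of connective quasi-coherent algebras on
$X$, which is opposite to the category of affine morphisms to $X$. The
forgetful functor to connective complexes is conservative, preserves
limits and filtered colimits, and has the left adjoint $\Sym$.

If $j$ is an open immersion, then $j^*$ preserves colimits and finite
limits of algebras. It has a right adjoint, given on underlying complexes
by $\tau_{\geq0}j_*$. Hence every algebra on the open substack is a
restriction.

\begin{defn}
The {\bf cellular} algebras form the smallest full subcategory of
$\Alg(X)$ which is closed under finite colimits and contains $\Sym E$, for
every connective perfect $E$ with $\pd E<\infty$.
\end{defn}

If $B$ is cellular, then $\spec B\to X$ is perfect, and its cotangent
complex has finite projective dimension, by Lemma~\ref{pd}. So if $X$ is
strongly perfect, then so is $\spec B$.

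Let $B\to C$ be a morphism of algebras with fiber $I$, and let $\phi:E\to
I$ be a morphism of complexes, with $E$ connective. We get a factorization
$$B\longrightarrow B\langle\phi\rangle:=B\otimes_{\Sym E}\O_X
\longrightarrow C\,.$$

\begin{lem}\label{cell}
Let $i\geq0$. Suppose that $E$ and $I$ are $i$-connective and that the
image of $\pi_i\phi$ generates $\pi_iI$ over $\pi_0B$. Then the fiber of
$B\langle\phi\rangle\to C$ is $(i+1)$-connective.
\end{lem}
\begin{proof}
The fiber of $B\to B\langle\phi\rangle$ is $I'=B\otimes_{\Sym
E}\Sym^{>0}E$, which is $i$-connective. The map $\phi$ factors through the
$B$-linear map $I'\to I$, so the latter is surjective on $\pi_i$. Its cone
is the fiber in question.
\end{proof}

\subsection{Thickenings}

\begin{defn}
Let $n\geq1$. An affine morphism $X\to X'$ of algebraic stacks is an {\bf
$n$-thickening} if the fiber of $\O_{X'}\to\O_X$ is $n$-connective. It is
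(strongly) perfect if the stack $X'$ is.
\end{defn}

A thickening is an isomorphism on truncations. A composition of
$n$-thickenings is an $n$-thickening.

\begin{lem}[Lifting]\label{lift}
Let $X\to X'$ be an $n$-thickening over $S$, let $Y\to S$ be perfect, and
let $f:X\to Y$ be an $S$-morphism. If $\pd f^*L_{Y/S}\leq n$, then $f$
extends to an $S$-morphism $X'\to Y$.
\end{lem}
\begin{proof}
Let $X_m\to X'$ be an $m$-thickening with fiber $I$. By the Hurewicz
theorem \cite[\S25.3.6]{SAG}, the complex $L_{X_m/X'}$ is
$(m+1)$-connective, with $\pi_{m+1}=\pi_mI$. The resulting derivation
defines a square-zero extension $X_m\to X_{m+1}$ by $\pi_mI[m]$ over $X'$,
and $X_{m+1}\to X'$ is an $(m+1)$-thickening.

Start with $X_n=X$. The obstruction to extending $f$ from $X_m$ to
$X_{m+1}$ lies in a group $\Hom(f^*L_{Y/S},H[m+1])$ with $H$ discrete, and
this group vanishes. So $f$ extends compatibly to all $X_m$. Each
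$\tau_{\leq s}X_m$ equals $\tau_{\leq s}X'$ for large $m$, and
$\Map(X',Y)=\varprojlim_s\Map(\tau_{\leq s}X',Y)$. Thus $f$ extends to
$X'$.
\end{proof}

Let $U\subset X$ be open. An {\em \'etale neighborhood} of $X\setminus U$
is a representable \'etale morphism $V\to X$ whose geometric fibers over
$X\setminus U$ are single points. The following is a derived form of
\cite[Theorems~B and~C]{Ry1}.

\begin{lem}[Gluing]\label{glue}
Let $V\to X$ be an \'etale neighborhood of $X\setminus U$, and let
$W=U\times_XV$. Suppose given a morphism of diagrams
$$(U\leftarrow W\to V)\longrightarrow(U'\leftarrow W'\to V')$$
consisting of $n$-thickenings, where $W'\to U'$ is \'etale and $W'\to V'$
is an open immersion. Let $X'$ be the pushout of the second diagram in
stacks. Then $X'$ is algebraic, and there is an $n$-thickening $X\to X'$
which restricts to $U\to U'$. If $U'$ and $V'$ are strongly perfect, then
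so is $X'$.
\end{lem}
\begin{proof}
We use descent in the $\infty$-topos of stacks. If a morphism of pushout
diagrams consists of cartesian squares, then the first diagram is
recovered from the induced morphism of pushouts by base change.

The diagram $U'\leftarrow W'=W'$ is cartesian over $U'\leftarrow W'\to
V'$. So $U'\to X'$ pulls back to $U'=U'$ and to $W'\to V'$, and is an open
immersion.

Let $P=W'\times_{U'}W'$. The diagonal $W'\to P$ is an open immersion. Put
$R=P\amalg_{W'}V'$, and map it to $V'$ by the second projection on $P$ and
the identity on $V'$. This map is representable and \'etale, and
$R\times_{V'}W'=P$. Hence $W'\leftarrow P\to R$, with the first projection
on the left, is cartesian over $U'\leftarrow W'\to V'$. Its pushout is
$W'\amalg_{W'}V'=V'$. So $V'\to X'$ pulls back to $W'\to U'$ and to $R\to
V'$, and is representable and \'etale. Thus $U'\amalg V'\to X'$ is an
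\'etale cover and $X'$ is geometric.

In the same way, the pushout of $U\leftarrow W\to V$ is geometric and
\'etale over $X$. Its geometric fibers are single points, so it is $X$. We
obtain $X\to X'$. The two squares in the given morphism of diagrams are
cartesian, since they involve \'etale morphisms with the same truncation.
So $X\to X'$ pulls back to $U\to U'$ and $V\to V'$, and is an
$n$-thickening.

Being perfect is an \'etale local property. The Mayer--Vietoris sequence
of the pushout gives $\pd L_{X'}\leq\max(\pd L_{U'},\pd L_{V'},1+\pd
L_{W'})$.
\end{proof}

\subsection{Loop spaces}

For a stack $X$, let $X^{S^N}$ be the stack $A\mapsto\Map(S^N,X(A))$.
There are the inclusion of constant loops $X\to X^{S^N}$ and its
retraction $\ev:X^{S^N}\to X$, which evaluates at the base point.

\begin{lem}\label{loop}
Let $X$ be strongly perfect and $N\geq2$.

(i) The stack $X^{S^N}$ is strongly perfect, $\ev$ is affine, and $X\to
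X^{S^N}$ is an $(N-1)$-thickening.

(ii) If $V\to X$ is representable and \'etale (an open immersion), then so
is $V^{S^N}\to X^{S^N}$.
\end{lem}
\begin{proof}
We have $X^{S^0}=X\times X$ and $X^{S^{m+1}}=X\times_{X^{S^m}}X$. So all
these stacks are algebraic and perfect, and
\begin{equation}\label{cot}
L_{X^{S^N}}|X=L_X\oplus L_X[N]\,.
\end{equation}
If $A$ is an ordinary ring, then $X(A)$ is a groupoid. So for $N\geq2$,
both $X\to X^{S^N}$ and $\ev$ are isomorphisms on truncations, and hence
affine. By~(\ref{cot}), $X^{S^N}$ is strongly perfect.

Since $X\to X^{S^2}$ has a retraction, it is a $1$-thickening. The
morphism $X\to X^{S^{m+1}}$ is the diagonal of $X\to X^{S^m}$. If $A\to B$
has fiber $I$, then $B\otimes_AB\to B$ has fiber $B\otimes_AI[1]$. So the
diagonal of an $n$-thickening is an $(n+1)$-thickening, and~(i) follows.

In~(ii), the truncation is $V_\cl\to X_\cl$, and the relative cotangent
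complex vanishes by~(\ref{cot}).
\end{proof}

\section{Extension across a closed subset}\label{sec.ext}

\subsection{Models}

In this section $G$ is a group of one of two kinds. For each we specify
the {\em standard bundles} on $BG$.

(i) $G$ is a finite group. The standard bundles are the finite sums of
copies of the regular representation.

(ii) $k\supset\qq$, and $G$ is a reductive group over $\qq$, not
necessarily connected. The standard bundles come from the finite
dimensional representations over $\qq$.

\begin{defn}
A {\bf model} is a strongly perfect stack $M$ with an affine morphism to
$BG$. The standard bundles on $M$ are the pullbacks of those on $BG$.
\end{defn}

Let $M$ be affine over $BG$ and $E$ a standard bundle. Then $R\Hom(E,-)$
is $t$-exact and preserves colimits. In Case~(i) it is a sum of copies of
the functor of sections on the affine $G$-cover of $M$. In Case~(ii) it is
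a functor of $G$-invariants. In particular $\pd E\leq0$, and
\begin{equation}\label{gen}
\text{$\pi_iF$ is the directed union of the images of the maps $E[i]\to F$,}
\end{equation}
for every $F\in\QC(M)$, where $E$ runs over the standard bundles.

If $E$ is a standard bundle on $BG$, then $\spec\Sym E$ is a model. Indeed,
in Case~(i) its cotangent complex is a standard bundle, and in Case~(ii)
its cohomological dimension is zero.

For the rest of this section we fix a model $M$ and an open substack
$j:M_0\to M$. We need a form of Deligne's formula.

\begin{lem}\label{deligne}
There is a connective perfect complex $J$ on $M$ and a map
$\epsilon:J\to\O_M$, invertible over $M_0$, such that
$$\varinjlim_m\Map(E\otimes J^{\otimes m},F)=\Map(j^*E,j^*F)\,,$$
for every standard bundle $E$ and every $F\in\QC(M)$.
\end{lem}
\begin{proof}
By~(\ref{gen}), there is a map $E_0\to\O_M$ from a standard bundle which
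vanishes exactly on $M\setminus M_0$. Let $K$ be the algebra of its derived
zero locus. Locally $K$ is a Koszul complex on functions $f_1,\ldots,f_s$,
so it is perfect. Let $\epsilon:J\to\O_M$ be the fiber of $\O_M\to K$.
Then $J$ is connective and perfect, and $j^*\epsilon$ is invertible.

Put $F_\infty=\varinjlim(J^\vee)^{\otimes m}\otimes F$. Since $E$ is
compact, it is enough to show that the cone $Q$ of $F_\infty\to
j_*j^*F_\infty=j_*j^*F$ vanishes. The map $K\to K\otimes K$ has a
$K$-linear retraction. So $K\otimes\epsilon$ is null as a $K$-linear map,
and so is its dual. Hence $K\otimes F_\infty=0$. Also $K\otimes
j_*j^*F=0$, by the projection formula. Thus $K\otimes Q=0$ and $j^*Q=0$.

Locally, $f_s$ therefore acts invertibly on the Koszul complex of
$f_1,\ldots,f_{s-1}$ with coefficients in $Q$. This complex vanishes after
inverting $f_s$, so it vanishes. By induction, $Q=0$.
\end{proof}

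\subsection{Extendable algebras}

It is not enough to ask that an algebra on $M_0$ extend to $M$. To get a
class closed under pushouts, we ask that every morphism out of it extend.

\begin{defn}
An algebra $D\in\Alg(M_0)$ is {\bf extendable} if the following holds. For
every $C\in\Alg(M)$ and every $u:D\to j^*C$, there is a morphism $B\to C$,
with $B$ cellular, and an equivalence $j^*B\simeq D$ over $j^*C$.
\end{defn}

\begin{lem}\label{closed}
The full subcategory of extendable algebras is closed under finite
colimits. It contains $\Sym(j^*E[i])$, for every standard bundle $E$ and
every $i\geq0$.
\end{lem}
\begin{proof}
A morphism $\Sym(j^*E[i])\to j^*C$ is a map of complexes $j^*E[i]\to
j^*C$. By Lemma~\ref{deligne}, it is the restriction of a map $E[i]\otimes
J^{\otimes m}\to C$. Take $B=\Sym(E[i]\otimes J^{\otimes m})$. The case
$E=0$ covers the initial object.

Now let $D=D_1\otimes_{D_0}D_2$, with all $D_i$ extendable, and let $D\to
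j^*C$ be given. Extend $D_1\to j^*C$ and $D_2\to j^*C$ to $B_1\to C$ and
$B_2\to C$. The remaining data amount to a morphism
$$D_0\longrightarrow D_1\times_{j^*C}D_2=j^*(B_1\times_CB_2)\,.$$
Extend it to $B_0\to B_1\times_CB_2$. Then $B_1\otimes_{B_0}B_2\to C$
extends $D\to j^*C$.
\end{proof}

\begin{lem}\label{retract}
Let $T\to M_0$ be a perfect closed immersion with $\pd L_{T/M_0}<\infty$.
Then $\O_T$ is a retract of an extendable algebra.
\end{lem}
\begin{proof}
We construct extendable algebras $D_i$, and morphisms $D_i\to\O_T$ with
$i$-connective fiber $I_i$. Start with $D_0=\O_{M_0}$. Given $D_i$, the
sheaf $\pi_iI_i$ is coherent. By~(\ref{gen}), applied to $j_*I_i$, there
is a standard bundle $E$ and a map $\phi:j^*E[i]\to I_i$ which is
surjective on $\pi_i$. Put $D_{i+1}=D_i\langle\phi\rangle$, and use Lemmas
\ref{cell} and~\ref{closed}.

Let $n\geq\max(1,\pd L_{T/M_0})$. Then $T\to\spec D_n$ is an
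$n$-thickening over $M_0$. By Lemma~\ref{lift}, the identity of $T$
extends to an $M_0$-morphism $\spec D_n\to T$.
\end{proof}

\subsection{Odd spheres}

Retracts of extendable algebras need not be extendable. The next lemma is
our substitute. We write $K\otimes D$ for the colimit of the constant
diagram with value $D$ over a space $K$.

\begin{lem}[Main]\label{sphere}
Let $\mathcal C$ be a category with finite colimits, and $\mathcal E$ a
full subcategory closed under finite colimits. Let $D$ be a retract of an
object of $\mathcal E$.

(i) The object $S^1\otimes D$ is in $\mathcal E$.

(ii) Let $N\geq3$ be odd, and let $\Phi:S^N\to\mathcal C$ be any diagram
with value $D$ at the base point. Then the colimit of $\Phi$ is in
$\mathcal E$.
\end{lem}
\begin{proof}
Part~(i) is Mather's trick. Let $s:D\to B$ and $r:B\to D$ satisfy
$rs\simeq\id$, with $B\in\mathcal E$. For $C\in\mathcal C$, consider the
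space of morphisms $f:D\to C$ and $g:B\to C$ together with homotopies
$f\simeq gs$ and $g\simeq fr$.

Eliminating $f$, we see that this functor of $C$ is corepresented by the
coequalizer of $\id_B$ and $sr$, which is in $\mathcal E$. Eliminating $g$
instead, we see that it is corepresented by the coequalizer of $\id_D$ and
$rs\simeq\id_D$, which is $S^1\otimes D$.

For~(ii), write $S^N$ as a join, that is, as the pushout of
$$S^1\longleftarrow S^1\times S^{N-2}\longrightarrow S^{N-2}\,.$$
All three spaces map to $S^N$ by null-homotopic maps, so $\Phi$ becomes
constant on each of them. Hence the colimit of $\Phi$ is the pushout of
some diagram
$$S^1\otimes D\longleftarrow S^{N-2}\otimes(S^1\otimes D)\longrightarrow
S^{N-2}\otimes D\,.$$
The first two objects are in $\mathcal E$ by~(i). The third is in
$\mathcal E$ by induction on $N$, starting from~(i). Since $\mathcal E$ is
full, we need not know the two morphisms.
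\end{proof}

From now on, when an odd integer $N\geq3$ has been fixed, we write
$\wt X=X^{S^N}$. By Lemma~\ref{loop}, $\wt M$ is a model via $\ev$, and
$\wt M_0$ is open in $\wt M$.

\begin{prop}\label{loopext}
Let $T\to M_0$ be a closed immersion, with $T$ strongly perfect. Then
$\O_{\wt T}\in\Alg(\wt M_0)$ is extendable with respect to $\wt
M_0\subset\wt M$.
\end{prop}
\begin{proof}
Evaluation gives a family of morphisms $\ev_x:\wt M_0\to M_0$,
parametrized by $x\in S^N$. A lift to $T$ of a map from $S^N$ to $M_0$ is
a section over $S^N$ of the family of fibers. So we have
$$\wt T=\varprojlim_{x\in S^N}\,T\times_{M_0,\ev_x}\wt M_0$$
in stacks over $\wt M_0$. In other words, $\O_{\wt T}$ is the colimit of
the diagram $x\mapsto\ev_x^*\O_T$ in $\Alg(\wt M_0)$.

The complex $L_{T/M_0}$ is the cone of $L_M|T\to L_T$, so it has finite
projective dimension. This persists after the affine base change $\ev$. By
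Lemma~\ref{retract}, applied to the model $\wt M$, the algebra $\ev^*\O_T$
is a retract of an extendable one. Now apply Lemmas \ref{closed}
and~\ref{sphere}.
\end{proof}

\subsection{The extension theorem}

\begin{them}\label{ext}
Let $V$ be almost of finite presentation, with an immersion into a model
$M$, and let $W\subset V$ be open. There is an integer $c\geq0$ with the
following property. Let $n\geq1$, let $W\to W'$ be a strongly perfect
$(n+c)$-thickening, and let $N>n+c$ be odd. Then there is a strongly
perfect $n$-thickening $V\to V'$, whose restriction to $W$ is
$$W\longrightarrow W'\longrightarrow(W')^{S^N}\,.$$
\end{them}
\begin{proof}
Choose open substacks $M_0\subset M_1\subset M$, such that $V\to M_1$ is a
closed immersion and $W$ is the preimage of $M_0$. Let $c\geq0$ bound both
$\pd(L_M|W)$ and the cohomological dimension of $M_0\to M$. By
Lemma~\ref{lift}, $W\to M_0$ extends to a morphism $W'\to M_0$, which is
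again a closed immersion.

We now work on the model $\wt M$, and write $j:\wt M_0\to\wt M$. Constant
loops give a closed immersion $V\to\wt M_1$. Choose $C\in\Alg(\wt M)$
restricting to $\O_V$ on $\wt M_1$. As constant loops are natural,
$W\to\wt{W'}$ is a morphism over $\wt M_0$. It corresponds to
$$u:\O_{\wt{W'}}\longrightarrow j^*C\,.$$
The fiber of $u$ is $(n+c)$-connective, by Lemma~\ref{loop} and because
$N-1\geq n+c$.

For $0\leq i\leq n$, we construct a cellular algebra $B_i$ and a morphism
$B_i\to C$, with fiber $I_i$, such that

(i) the restriction of $B_i\to C$ to $\wt M_0$ is $u$,

(ii) $I_i$ is $i$-connective over $\wt M_1$.

\noindent Proposition~\ref{loopext} provides $B_0\to C$ satisfying~(i).
Condition~(ii) holds because $\O\to\O_V$ is surjective on $\pi_0$.

Suppose $B_i$ is given and $i<n$. Both $\spec B_i$ and $V$ are almost of
finite presentation. So over $\wt M_1$, the sheaf $\pi_iI_i$ is finitely
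generated over $\pi_0B_i$. By~(\ref{gen}), there is a standard bundle $E$
and a map $\phi:E[i]\to I_i$, whose image generates $\pi_iI_i$ over $\wt
M_1$.

The morphism $j$ has the same truncation as $M_0\to M$, so $\pd j^*E\leq
c$. By~(i), the complex $j^*I_i[-i]$ is $(c+1)$-connective. Therefore
$j^*\phi=0$. By Lemma~\ref{deligne}, $\phi$ vanishes on $E[i]\otimes
J^{\otimes m}$ for some $m$. So it factors through a map
$$\psi:E[i]\otimes K_m\longrightarrow I_i\,,$$
where $K_m$ is the cone of $J^{\otimes m}\to\O$. The source of $\psi$ is
$i$-connective, perfect, of finite projective dimension, and zero over
$\wt M_0$. Hence $B_{i+1}=B_i\langle\psi\rangle$ is cellular and
satisfies~(i). It satisfies~(ii) by Lemma~\ref{cell}.

Finally, let $V'=\spec(B_n|\wt M_1)$.
\end{proof}

\section{Existence of perfect thickenings}\label{sec.exist}

\subsection{Charts}

\begin{lem}\label{immerse}
Let $V$ be almost of finite presentation, and let $q:V\to BG$ be
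quasi-affine, with $G$ as in Section~\ref{sec.ext}. Then $V$ admits an
immersion into a model.
\end{lem}
\begin{proof}
Write $V=[T/G]$, so that $T_\cl$ is a quasi-affine scheme. Let
$f\in\Gamma(T_\cl,\O)$ be such that $T_f$ is affine. We claim that a power
of $f$ lifts to $T$.

Suppose that $g$ lifts a power of $f$ to $\tau_{\leq m}T$. The obstruction
to lifting $g$ to the square-zero extension $\tau_{\leq m+1}T$ is
$\delta(g)$, for a derivation $\delta$ with values in
$H^{m+2}(T_\cl,\pi_{m+1}\O_T)$. This group vanishes after inverting $f$.
So $\delta(g^s)=sg^{s-1}\delta(g)=0$ for large $s$. For all large $m$ the
group itself vanishes. This proves the claim.

If $g$ is such a lift to $T$, then $\pi_0\Gamma(T,\O)[1/g]$ is the
coordinate ring of $(T_f)_\cl$. Finitely many $T_f$ cover $T$. So finitely
many elements of $\pi_0\Gamma(T,\O)$ define an immersion of $T$ into an
affine space. By~(\ref{gen}), they lie in the image of a map $E\to
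q_*\O_V$ from a standard bundle on $BG$. The corresponding morphism
$V\to\spec\Sym E$ is an immersion.
\end{proof}

The next construction is the one underlying \'etale d\'evissage
\cite{Ry1}.

\begin{lem}\label{filter}
Let $X$ be as in Theorem~\ref{A}. There are open substacks
$$X=U_1\supset U_2\supset\ldots\supset U_e=\varnothing$$
and separated \'etale neighborhoods $V_d\to U_d$ of $U_d\setminus
U_{d+1}$, such that every $V_d$ admits an immersion into a model.
\end{lem}
\begin{proof}
In both cases of Theorem~\ref{A} we have a separated representable \'etale
cover $V=[T/\GL_r]\to X$, with $T$ quasi-affine. In Case~(i), take $r=0$
and any affine \'etale cover. By Zariski's main theorem, $V\to X$ is
quasi-affine. Hence so is $T\to X$.

Remove all diagonals from the $d$-fold product $V\times_X\ldots\times_XV$,
and let $V_d$ be the quotient of the result by the symmetric group
$\Sigma_d$. Thus $V_d$ parametrizes $d$-element subsets of the fibers of
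$V\to X$. It is separated, representable and \'etale over $X$. Its image
$U_d$ is the locus where the geometric fibers of $V\to X$ have at least
$d$ points, and is empty for large $d$. Over $U_d\setminus U_{d+1}$, the
geometric fibers of $V_d$ are single points.

Finally, $V_d=[T_d/G]$, where $G=\GL_r^d\rtimes\Sigma_d$ and $T_d$ is open
in $T\times_X\ldots\times_XT$. This product is quasi-affine over $T$. So
Lemma~\ref{immerse} applies.
\end{proof}

\subsection{Hidden smoothness}

We can now prove Theorem~\ref{A}, in a slightly stronger form.

\begin{them}\label{main}
Let $X$ be as in Theorem~\ref{A}. For every $n\geq1$, there is a strongly
perfect $n$-thickening $X\to X'$.
\end{them}
\begin{proof}
Use Lemma~\ref{filter}. We prove by descending induction on $d$ that $U_d$
has strongly perfect $n$-thickenings for all $n$. For $d=e$ there is
nothing to prove.

Put $U=U_{d+1}$, $V=V_d$ and $W=U\times_XV$. Let $c$ be the constant which
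Theorem~\ref{ext} attaches to $W\subset V$. Given $n$, the induction
hypothesis provides a strongly perfect $(n+c)$-thickening $U\to U'$. Let
$W'\to U'$ be the \'etale morphism with $W'\times_{U'}U=W$. It is
quasi-affine, so $W\to W'$ is a strongly perfect $(n+c)$-thickening.

Fix an odd $N>n+c$. Theorem~\ref{ext} gives a strongly perfect
$n$-thickening $V\to V'$ which restricts to $W\to\wt{W'}$. By
Lemma~\ref{loop}, $U\to\wt{U'}$ is a strongly perfect $n$-thickening, and
$\wt{W'}\to\wt{U'}$ is \'etale. Now apply Lemma~\ref{glue} to
\[(U\leftarrow W\to V)\longrightarrow
(\wt{U'}\leftarrow\wt{W'}\to V')\,.\qedhere\]
\end{proof}

A quasi-finite resolving algebra is the union of its finite truncations
\cite[\S3.2]{Beh}. Here is the global version of this fact.

\begin{cor}
Let $X$ be as in Theorem~\ref{A}. There is a tower $\ldots\to X_{(2)}\to
X_{(1)}$ of perfect stacks with limit $X$, such that $X\to X_{(n)}$ is an
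$n$-thickening.
\end{cor}
\begin{proof}
Given a strongly perfect $X_{(n)}$, let $X_{(n+1)}$ be a strongly perfect
$m$-thickening of $X$, with $m>\max(n,\pd L_{X_{(n)}})$. Then use
Lemma~\ref{lift}.
\end{proof}

\begin{scholium}\label{schol}
If an open substack $U\subset X$ is already strongly perfect, then $X'$
can be chosen to restrict to $\Map(S^{N_1}\times\ldots\times S^{N_s},U)$
over $U$, for some odd $N_1,\ldots,N_s$.
\end{scholium}
\begin{proof}
Run the induction on the open substacks $U\cup U_d$, starting from the
identity of $U$.
\end{proof}

\subsection{Two examples}

In both examples $k$ is a field. The first shows that some modification of
$U$ is unavoidable in Scholium~\ref{schol}. As in
\cite[Example~3.11]{Beh}, the obstruction is a determinant.

\begin{numex}
Let $Q$ be the cone $xy=z^2$, let $Q_0$ be its smooth locus, and let $F$
be the ideal $(x,z)$. Then $X=\spec_Q\Sym(F[1])$ is almost of finite
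presentation, and it is perfect over $Q_0$. Since the canonical bundle of
$Q_0$ is trivial, the determinant of $L_X|Q_0$ is the inverse of $F|Q_0$.
This line bundle does not extend to a line bundle on $Q$. So no perfect
thickening of $X$ is an isomorphism over $Q_0$.
\end{numex}

The second example shows that the amplitude in Theorem~\ref{A} cannot be
bounded independently of $X$.

\begin{numex}\label{ex.amp}
Let $d\geq2$, and let $\Mm\subset k[x_1,\ldots,x_d]$ be the ideal of the
origin. The morphism $\nu:\aaa^d\to\spec(k+\Mm^2)$ is an isomorphism away
from the origin. Glue $\aaa^d$ to $\spec(k+\Mm^2)$ along $\aaa^d\setminus0$.
The result is an integral scheme $X$ of finite type, with two origins.
Their cotangent spaces are $\Mm/\Mm^2$ and $\Mm^2/\Mm^4$, which have
different dimensions.

Let $E$ be a perfect complex on $X$ with $\pi_0E=\Omega_X$, of
Tor-amplitude contained in the homological degrees $[0,a]$. We claim that
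$a\geq d-1$.

Pull back $E$ along the two morphisms $\aaa^d\to X$, to get $E_1$ and
$E_2$. They agree on $\aaa^d\setminus0$. The local cohomology of $\O$ at
the origin sits in homological degree $-d$. So that of $E_i^\vee\otimes
E_{i'}$ sits in degrees $\leq a-d$. If $a\leq d-2$, it follows that
restriction to $\aaa^d\setminus0$ is bijective on all four groups
$\Hom(E_i,E_{i'})$. Then $E_1\simeq E_2$. Taking $\pi_0$ of the fibers at
the origin, we find that the two cotangent spaces are isomorphic, a
contradiction.

Thus every perfect derived scheme with truncation $X$ has amplitude at
least $d-1$. For $d\geq3$, the scheme $X$ has no perfect obstruction
theory in the sense of \cite{BF}.
\end{numex}

\section{Approximation}\label{sec.approx}

In this section $k=\zz$, and stacks are no longer assumed noetherian. All
Deligne--Mumford stacks have separated diagonal. We use two known facts.

(a) (Rydh \cite[Theorem~D]{Ry2}.) Let $X$ be an ordinary Deligne--Mumford
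stack over an ordinary algebraic space $S_0$ of finite type over $\zz$.
Then $X$ is a cofiltered limit, with affine transition maps, of ordinary
Deligne--Mumford stacks of finite type over $S_0$. If $X$ is an algebraic
space, then these may be taken to be algebraic spaces.

(b) If $E$ is an almost perfect complex on an algebraic stack, then
$\Map(E,-)$ preserves filtered colimits of complexes whose homotopy
sheaves vanish above a fixed degree. On affine schemes this is the
definition of almost perfect. It follows in general by descent along a
hypercover by affine schemes, because only finitely many levels
contribute.

\begin{prop}\label{liftapprox}
Let $S_0$ be a perfect algebraic space and $X$ a Deligne--Mumford stack
over $S_0$. Let $f_0:X_\cl\to Y_0$ be an affine $S_0$-morphism to an
ordinary Deligne--Mumford stack of finite type over $\zz$. Assume that
$S_0=\spec\zz$, or that $Y_0$ is an algebraic space. Then $f_0$ is the
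truncation of an $S_0$-morphism $X\to Y$, with $Y$ strongly perfect.
\end{prop}
\begin{proof}
We first construct compatible $S_0$-morphisms $f_m:\tau_{\leq m}X\to Y_m$,
where $Y_m$ is almost of finite presentation and $\tau_{\leq
m}Y_{m+1}=Y_m$.

Let $H=\pi_{m+1}\O_X$. The square-zero extension $\tau_{\leq m+1}X$ of
$\tau_{\leq m}X$ is classified by a map $L_{\tau_{\leq m}X/S_0}\to
H[m+2]$. This induces a map
$$L_{Y_m/S_0}\longrightarrow f_{0*}H[m+2]\,.$$
As $f_0$ is affine, $f_{0*}H$ is discrete, and so it is the union of its
coherent subsheaves. By~(b), our map factors through $H'[m+2]$, for a
coherent $H'\subset f_{0*}H$. Let $Y_{m+1}$ be the corresponding
square-zero extension of $Y_m$ by $H'[m+1]$. By functoriality of
square-zero extensions, $f_m$ extends to $f_{m+1}$.

Endow the \'etale topos of $Y_0$ with the sheaf $\varprojlim\O_{Y_m}$. We
get a Deligne--Mumford stack $Y_\infty$, almost of finite presentation,
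and a factorization $X\to Y_\infty\to S_0$.

By assumption, the pullback of $L_{S_0}$ to $Y_\infty$ has projective
dimension at most $n$, for some $n\geq1$. By Theorem~\ref{main}, there is
a strongly perfect $n$-thickening $Y_\infty\to Y$. By Lemma~\ref{lift},
the morphism $Y_\infty\to S_0$ extends to $Y$.
\end{proof}

We also need a supply of perfect complexes. For algebraic spaces, part~(i)
of the next lemma is known (see \cite[\S9.6.1]{SAG}). We obtain it from
cotangent complexes.

\begin{lem}\label{indcell}
Let $Z$ be a Deligne--Mumford stack.

(i) For connective $F\in\QC(Z)$, the sheaf $\pi_0F$ is the union of the
images of maps $E\to F$, with $E$ connective and perfect and $\pd
E<\infty$.

(ii) Every object of $\Alg(Z)$ is a filtered colimit of cellular algebras.
\end{lem}
\begin{proof}
Let $Z[F]=\spec(\O_Z\oplus F)$ be the trivial square-zero extension. Write
$Z[F]_\cl$ as a limit as in~(a). By Proposition~\ref{liftapprox}, each
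projection is the truncation of an affine morphism $Z[F]\to Y_\lambda$,
with $Y_\lambda$ strongly perfect. The pullback $E_\lambda$ of
$L_{Y_\lambda}$ to $Z$ is connective, perfect and of finite projective
dimension. Consider the composition
$$E_\lambda\longrightarrow L_{Z[F]}|Z\longrightarrow F\,,$$
where the second map is the tautological derivation. On $\pi_0$, the
second map is surjective. The first maps are jointly surjective, because
K\"ahler differentials commute with filtered colimits. This proves~(i).

If $\pd E\leq b$, then $\Hom(E,F)=\Hom(E,\tau_{\leq b}F)$ by
Lemma~\ref{pd}. So $E$ is compact by~(b). If $E$ is also connective, then
$\Sym E$ is compact in $\Alg(Z)$. Hence all cellular algebras are compact.

These objects detect equivalences. For suppose that $C\to C'$ induces
equivalences $\Map(E,C)\to\Map(E,C')$, for all $E$ as in~(i). Applying~(i)
to $C'$, we see that $C\to C'$ is surjective on $\pi_0$, so its fiber is
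connective. Applying~(i) to the successive shifts of the fiber, we see
that the fiber is zero.

The functor from ind-objects in cellular algebras to $\Alg(Z)$ is thus
fully faithful, preserves colimits, and has a conservative right adjoint.
So it is an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
If $S$ is affine, let $S_0=\spec\zz$. Otherwise $X$ and $S$ are algebraic
spaces, and we use (a) and Proposition~\ref{liftapprox} to find an affine
morphism $S\to S_0$ to a perfect algebraic space.

Applying (a) and Proposition~\ref{liftapprox} to $X\to S_0$, we get an
affine $S_0$-morphism $X\to Y$, with $Y$ perfect. Then $Y\to S_0$ is
perfect, and so is its base change
$$Z=Y\times_{S_0}S\longrightarrow S\,.$$
Both $X$ and $Z$ are affine over $Y$. So $X=\spec C$, for some
$C\in\Alg(Z)$. By Lemma~\ref{indcell}, $C$ is a filtered colimit of
cellular algebras $B_\alpha$. The stacks $X_\alpha=\spec B_\alpha$ prove
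the first claim.

Suppose now that $X_\cl\to S_\cl$ is of finite presentation. Then
$\pi_0B_\alpha\to\pi_0C$ is surjective for some $\alpha$, and its kernel
is a finitely generated ideal. The fiber $I$ of $B_\alpha\to C$ is
connective, and $\pi_0I$ maps onto this ideal. By Lemma~\ref{indcell}~(i),
there is a connective perfect complex $E$ and a map $\phi:E\to I$ whose
image generates the ideal. Then $\pi_0B_\alpha\langle\phi\rangle=\pi_0C$,
and we take $X'=\spec B_\alpha\langle\phi\rangle$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHR} J.~Alper, J.~Hall and D.~Rydh. A Luna \'etale slice theorem
for algebraic stacks. {\em Ann. of Math.} 191, 2020.

\bibitem{Beh} K.~Behrend. Differential graded schemes I: Perfect resolving
algebras. Preprint, arXiv, December 2002.

\bibitem{BF} K.~Behrend and B.~Fantechi. The intrinsic normal cone. {\em
Invent. Math.} 128, 1997.

\bibitem{CFK} I.~Ciocan-Fontanine and M.~Kapranov. Derived Quot schemes.
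{\em Ann. Sci. \'Ecole Norm. Sup.} 34, 2001.

\bibitem{CLO} B.~Conrad, M.~Lieblich and M.~Olsson. Nagata
compactification for algebraic spaces. {\em J. Inst. Math. Jussieu} 11,
2012.

\bibitem{Ef} A.~Efimov. Wall finiteness obstruction for DG categories.
Preprint, 2023.

\bibitem{HLLP} J.~Hall, A.~Lamarche, P.~Lank and F.~Peng. Compact
approximation and descent for algebraic stacks. arXiv:2504.21125.

\bibitem{HR} J.~Hall and D.~Rydh. Perfect complexes on algebraic stacks.
{\em Compos. Math.} 153, 2017.

\bibitem{Kon} M.~Kontsevich. Enumeration of rational curves via torus
actions. In {\em The moduli space of curves}, Progr. Math. 129,
Birkh\"auser, 1995.

\bibitem{LN} J.~Lipman and A.~Neeman. Quasi-perfect scheme-maps and
boundedness of the twisted inverse image functor. {\em Illinois J. Math.}
51, 2007.

\bibitem{DAG} J.~Lurie. {\em Derived algebraic geometry}. PhD thesis, MIT,
2004.

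\bibitem{SAG} J.~Lurie. {\em Spectral algebraic geometry}. Book
manuscript, 2018.

\bibitem{Ma} M.~Mather. Counting homotopy types of manifolds. {\em
Topology} 4, 1965.

\bibitem{Ry1} D.~Rydh. \'Etale d\'evissage, descent and pushouts of
stacks. {\em J. Algebra} 331, 2011.

\bibitem{Ry2} D.~Rydh. Noetherian approximation of algebraic spaces and
stacks. {\em J. Algebra} 422, 2015.

\bibitem{Sch} T.~Sch\"urg. Deriving Deligne--Mumford stacks with perfect
obstruction theories. {\em Geom. Topol.} 17, 2013.

\bibitem{TT} R.~W. Thomason and T.~Trobaugh. Higher algebraic $K$-theory
of schemes and of derived categories. In {\em The Grothendieck Festschrift
III}, Progr. Math. 88, Birkh\"auser, 1990.

\bibitem{To} B.~To\"en. Proper local complete intersection morphisms
preserve perfect complexes. arXiv:1210.2827.

\bibitem{TV} B.~To\"en and G.~Vezzosi. Homotopical algebraic geometry II:
Geometric stacks and applications. {\em Mem. Amer. Math. Soc.} 193, 2008.

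\end{thebibliography}

\end{document}
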